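\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}

\title[A nonlocal Weyl law for complex potentials]{A nonlocal Weyl law for Schr\"odinger operators with complex potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $-\Delta+gV$ on $\R^d$, $d\ge1$, as $g\to\infty$, for bounded, compactly supported, complex $V$. The sum of the imaginary parts of the eigenvalues is shown to be asymptotically at most $g^{d+1}/(\log g)^d$ times an explicit integral over the space of lines. For a class of random continuous potentials this bound is attained, and the number of eigenvalues is asymptotic to an explicit multiple of $(g/\log g)^d$. As a consequence we find sharp semiclassical constants for complex potentials.
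\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^d$ be open, bounded and convex. This paper concerns the operators
\begin{equation}\label{eq:H}
H_g=H_g(V)=-\Delta+gV\quad\text{on}\quad L^2(\R^d)\qquad(g\to\infty),
\end{equation}
where $V$ is bounded and vanishes outside $\Omega$. When $V$ is real, Weyl's law says that the number of eigenvalues is asymptotic to a constant times $g^{d/2}\int V_-^{d/2}$. When $V$ is complex there can be many more. The basic example is the dissipative barrier $-\Delta+i\gamma\chi_{R\Omega}$, which is unitarily equivalent to $R^{-2}H_g(i\chi_\Omega)$ with $g=\gamma R^2$. Our goal is to find the formula that replaces Weyl's law for complex potentials.

\subsection{Existing Bounds for Sums and Numbers of Eigenvalues}

For a barrier on the half-line with a compactly supported background potential, Stepanenko \cite{St} proved that the number of eigenvalues is $O(R^2/\log R)$, that is, $O(g/\log g)$. This order is attained, by a result of Cuenin \cite{Cu1}. The bounds available for general $V$ have no logarithm. Korotyaev \cite{Ko} gives $O(g)$ in one dimension. In odd dimensions Frank, Laptev and Safronov \cite{FLS} give $O(g^{d+1})$, and counting resonances in a disc of radius $O(g)$ gives $O(g^d)$; see \cite{DZ,Cu2} for this method.

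Lieb--Thirring inequalities hold for the eigenvalues outside a sector around $[0,\infty)$ \cite{FLLS}. Barriers show that the order predicted by Weyl's law is exceeded when all eigenvalues are included \cite{BS,BPS,Cu1}. Frank and Sabin \cite{FS} and Frank \cite{Fr} bound sums over all eigenvalues by \emph{powers} of integrals of $|V|$. For instance, $\sum|\Im\lambda|\le Cg^2\|V\|_{L^1}^2$ if $d=1$. Cuenin and Frank \cite{CF} call this a violation of locality. Among other things, they ask whether it is generic, how its size depends on the potential, and what causes it.

Weyl laws for randomly perturbed non-self-adjoint operators are due to Hager and Sj\"ostrand \cite{HS,Sj2}. In the scaling \eqref{eq:H}, laws of that kind concern $|\lambda|=O(g)$. We shall see that most eigenvalues typically lie much further out, where $|\lambda|\asymp(g/\log g)^2$.

\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.3}
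\begin{tabular}{|p{2.9cm}||p{3.2cm}|p{5.1cm}|}
\hline
& Literature & This Paper ($d\ge1$)\\
\hline\hline
$\sum|\Im\lambda|$, any $V$ & $O(g^2)$, $d=1$ & $O(g^{d+1}/(\log g)^d)$, sharp constant\\
\hline
Number, any $V$ & $O(g^d)$, $d$ odd & $O((g/\log g)^d)$, sharp order\\
\hline
Number, special $V$ & $\asymp g/\log g$ for barriers, $d=1$ & $\sim c(V)(g/\log g)^d$ for random $V$, with $c(V)$ explicit\\
\hline
\end{tabular}
\vspace{2mm}
\caption{Large $g$ estimates for $H_g$. For even $d$, our counts leave out the unit disc.}
\end{table}

\subsection{Summary of Results}

We parametrise oriented lines $\ell=z+\R\omega$ by $\omega\in S^{d-1}$ and $z\in\omega^\perp$, and put $d\ell=d\omega\,dz$. If $d=1$, there are two lines, each of mass one. For real, bounded, compactly supported $W$ define
\begin{equation}\label{eq:X}
T_\tau W(\ell)=\sup_{\mathcal I}\sum_{I\in\mathcal I}\Big(\int_IW-\tau\Big),\qquad
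\X(W)=\frac1{(2\pi)^d}\int\!\!\int_0^\infty T_\tau W(\ell)\,\tau^{d-1}d\tau\,d\ell,
\end{equation}
where $\mathcal I$ runs over the finite, possibly empty, families of disjoint closed segments of $\ell$. If $W\ge0$, then $T_\tau W=(\int_\ell W-\tau)_+$, so $\X$ is given by the X-ray transform:
\begin{equation}\label{eq:Xpos}
\X(W)=\frac1{d(d+1)(2\pi)^d}\int\Big(\int_\ell W\Big)^{d+1}d\ell .
\end{equation}

The first result holds for every potential.
\begin{enumerate}[label=(A)]
\item (Theorem \ref{thm:upper}) As $g\to\infty$,
\[
\sum_\lambda(\Im\lambda)_+\le\big(\X(\Im V)+o(1)\big)\frac{g^{d+1}}{(\log g)^d}.
\]
\end{enumerate}
The theorem is uniform in $V$. It gains a factor $(1+2s)^{-d}$ if $V\in H^s$, $0\le s<1/2$.

No asymptotic formula of this kind holds for all $V$, since there are non-real potentials without eigenvalues at any coupling \cite{Ch}. One does hold once an arbitrarily small random continuous function, independent of $g$, is added to an arbitrary smooth potential (Assumption \ref{ass:random}, here with $s=0$).
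\begin{enumerate}[label=(B)]
\item (Theorem \ref{thm:weyl}) For such $V$, equality holds in (A), and the number of eigenvalues in the upper half-plane satisfies
\[
\Big(\frac{\log g}{g}\Big)^dN_+(H_g)\longrightarrow\frac1{(2\pi)^d}\int\!\!\int_0^\infty|\mathcal I_\tau(\ell)|\,\tau^{d-1}d\tau\,d\ell .
\]
Both limits hold in mean. Here $|\mathcal I_\tau(\ell)|$ is the total length of the family in $\overline\Omega$ that attains $T_\tau(\Im V)(\ell)$. If $\Im V>0$ in $\Omega$, the limit is
\[
\frac1{d(2\pi)^d}\int|\ell\cap\Omega|\Big(\int_\ell\Im V\Big)^dd\ell .
\]
\end{enumerate}

Together, (A) and (B) determine sharp constants.
\begin{enumerate}[label=(C)]
\item (Theorem \ref{thm:sharp}) As $g\to\infty$,
\[
\sup_{|V|\le\chi_\Omega}\sum_\lambda(\Im\lambda)_+\sim\frac{|\Omega|^2g^{d+1}}{(2\pi\log g)^d},
\qquad
\sup_{|V|\le\chi_\Omega}N_+(H_g)\asymp\frac{|\Omega|^2g^{d}}{(\log g)^d},
\]
and the constant in the second relation is determined up to a factor $e$.
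\end{enumerate}
So the logarithm found in \cite{St} for barriers is common to all potentials and dimensions, and the volume in Weyl's law is replaced by its square. We also find the best constant when $\X$ is replaced by $(\int|\Im V|^{(d+1)/2})^2$.

The mechanism is the following. A wave of frequency $k=\tau g/\log g$ that crosses a segment $I$ is amplified by $\exp(\frac g{2k}\int_I\Im V)$. To form an eigenfunction it must also be turned around. By Plancherel's theorem a bounded potential does this, for most waves, with amplitude at most about $g^{-1/2}$, and a random potential achieves this amplitude. Gain exceeds loss exactly when $\int_I\Im V>\tau$. This answers the three questions from \cite{CF} mentioned above, for $\sum|\Im\lambda|$ and bounded compactly supported potentials.

The proof of (A) combines a normal form for the rough part of $V$ with phase space weights and Weyl's inequalities. The last two tools are used in a similar way by Sj\"ostrand \cite{Sj1}. The proof of (B) exploits complex symmetry to lift small singular values, an idea from \cite{Sj2}, and uses quasimodes in the spirit of Davies \cite{Da}. Here we need the exact polynomial scale of the small singular values (Lemma \ref{lem:wegner}). Cancellation in random complex potentials was used by Cuenin and Merz \cite{CM} to bound single eigenvalues.

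\subsection{Notations and Conventions}

Eigenvalues are those in $\C\setminus[0,\infty)$, repeated according to algebraic multiplicity, and $N(H_g)$ is their number. We write $L=\log g$, $H_0=-\Delta$ and
\[
\Sigma_g(V,y)=\frac{L^d}{g^{d+1}}\sum_{\Im\lambda>0}(\Im\lambda-yg)_+\qquad(y\in\R).
\]
\emph{If $d$ is even, eigenvalues with $|\lambda|<1$ are left out of $N$, $N_+$ and $\Sigma_g$.} We do not estimate their number. By Lemma \ref{lem:crude}, they may be put back in $\Sigma_g$ when $y\ge0$, so our results on sums cover all eigenvalues.

Singular values $s_j$ are listed in decreasing order, $\|\cdot\|_2$ is the Hilbert--Schmidt norm, and $\|\wedge^nA\|=s_1(A)\cdots s_n(A)$. Constants $C,c>0$ do not depend on $g$, which is always large. The functional $T_\tau$ is monotone and convex, satisfies $|T_\tau W-T_\tau W'|\le\int_\ell|W-W'|$, and vanishes if $\tau\ge\int_\ell W_+$. Hence $\X$ is $L^1$-continuous on sets of uniformly bounded functions supported in a fixed ball.

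\section{Upper Bound}

All estimates in this section are uniform over the following class.

\begin{assumption}\label{ass:class}
Fix $s\in[0,1/2)$, $M>0$ and a real $W\in L^\infty(\R^d)$ vanishing outside $\Omega$. Put $\kappa=1+2s$. The class $\mathcal V$ consists of all $V$ that vanish outside $\Omega$ and satisfy
\[
\|V\|_{L^\infty}\le M,\qquad\|V\|_{H^s}\le M,\qquad\Im V\le W.
\]
\end{assumption}

\subsection{Preliminaries}

\begin{lemma}\label{lem:crude}
Every eigenvalue satisfies $|\Im\lambda|\le Mg$ and $|\lambda|\le Cg^2$. For $0<\delta<1$,
\[
\sum_{|\lambda|\le g^{2-\delta}}\min(1,|\lambda|)\le Cg^{d-\delta/8},
\]
where no eigenvalue is left out. If $d$ is odd, the summand may be replaced by $1$.
\end{lemma}

\begin{proof}
Let $\chi\in C_c^\infty$ equal $1$ on $\Omega$. Continue $R_0(k)=\chi(H_0-k^2)^{-1}\chi$ from $\Im k>0$ to the Riemann surface of the logarithm. We use the following standard facts \cite[Chapters 2, 3]{DZ}, \cite{Vo}. For $0\le\arg k\le\pi$, the operator $R_0(k):L^2\to H^j$ has norm $O((1+|k|)^{j-1})$ for $j=0,2$, apart from a rank one term of norm $O(1/|k|)$ when $d\le2$ and $|k|\le1$. For fixed $m\in\Z$, the difference $R_0(e^{im\pi}k)-R_0(k)$ has singular values $O(\exp(C|k|-cj^{1/(d-1)}))$ if $d\ge2$. If $d=1$, it has rank at most two and norm $O(e^{C|k|}/|k|)$.

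The first assertions follow from the numerical range and the Birman--Schwinger principle. Put $K=g^{1-\delta/2}$. In the sector $0<|k|\le2K$, $|\arg k-\pi/2|\le4\pi/\delta$ we obtain
\[
\|R_0(k)\|\le e^{CK}(1+1/|k|),\qquad s_j(R_0(k))\le CKj^{-2/d}\quad(j\ge CK^{d-1}).
\]
Hence, for a suitable integer $n=O(K^{d-1})$, the function
\[
D(k)=(k/K)^n\det\big(1-(-gVR_0(k))^{d+1}\big)
\]
satisfies $\log|D|\le C(gK)^{d/2}$ in the sector. Since $\|gVR_0(iK)\|\le1/2$, we also have $\log|D(iK)|\ge-C(gK)^{d/2}$. Each eigenvalue $k^2$ gives a zero of at least the same multiplicity. The Green function of the sector with pole at $iK$ is at least $c(|k|/K)^{\delta/8}$ when $0<\arg k<\pi$ and $|k|\le K$. So the Poisson--Jensen formula bounds the sum by $CK^{\delta/8}(gK)^{d/2}\le Cg^{d-\delta/8}$. For odd $d$, the function $D$ is entire and we use the disc $|k|\le2K$ instead.
\end{proof}

\begin{lemma}\label{lem:dist}
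Let $\Omega'\supset\overline\Omega$ be open and bounded. There are a smooth convex $F$, with Hessian $F''$ constant near infinity, and a smooth real $\chi_0$, equal to $1$ outside $\Omega'$, such that $F''\ge c\chi_0^2$ and the following holds. For $0<\theta<c$, every eigenvalue of $H_g$ with $\Im\lambda>0$ is an eigenvalue, of at least the same multiplicity, of
\[
H^\theta=-\nabla\cdot(1+i\theta F'')^{-2}\nabla+v_\theta+gV,
\]
where $v_\theta$ is a function with $\|v_\theta\|_{L^\infty}\le C\theta$.
\end{lemma}

\begin{proof}
By convexity and compactness, there are finitely many closed balls $\overline B_{r_i}(x_i)\supset\Omega$ whose intersection lies in $\Omega'$. Take $F=\sum_if(|x-x_i|^2-r_i^2)$, where $f$ is smooth and convex, $f=0$ on $(-\infty,0]$, $f'>0$ on $(0,\infty)$, and $f'=1$ near infinity. Then $F=0$ on $\Omega$, $F''$ is positive definite outside the intersection, and $F''$ is a scalar $c_0>0$ near infinity.

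The rest is the usual distortion argument \cite{Hu}. For small real $\vartheta$, the unitary change of variables $x\mapsto x+\vartheta\nabla F$ turns $H_g$ into the stated operator with $\vartheta$ in place of $i\theta$. This family is holomorphic in $|\vartheta|<c$, with domain $H^2$ and essential spectrum $(1+c_0\vartheta)^{-2}[0,\infty)$. That ray avoids $\lambda$ for $\vartheta\in i[0,\theta]$. The eigenvalue is constant for real $\vartheta$, so it persists by analytic continuation.
\end{proof}

The next lemma expresses $\X$ as a phase space integral. Its one-dimensional core is known: $T_\tau W$ is the upward truncated variation of a primitive of $W$, studied by {\L}ochowski \cite{Lo}.

\begin{lemma}\label{lem:weight}
Let $U\in L^\infty$ be real and vanish outside a bounded open set $\Omega'$, and let $\kappa',\eps>0$. There is a smooth function $\psi(x,\eta)$ with values in $[0,\kappa']$, bounded derivatives and bounded support in $x$, such that $\psi=0$ for small $|\eta|$, $\eta\cdot\nabla_x\psi\ge\|U\|_{L^\infty}$ for $x\in\Omega'$ and large $|\eta|$, and
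\[
\frac1{(2\pi)^d}\int_{\Omega'\times\R^d}(U-\eta\cdot\nabla_x\psi)_+\,dx\,d\eta\le\kappa'^{-d}\X(U)+\eps.
\]
\end{lemma}

\begin{proof}
Let $u$ be a step function on an interval. Let $p$ start from $0$ and solve $p'=u$, except that $p'=0$ whenever $p$ would otherwise leave $[0,\tau]$. Each excursion of $p$ from $0$ that reaches $\tau$ defines a segment $I$, from its start to its last visit to $\tau$. We have $u\ge p'$ on these segments and $u\le p'$ off them. Thus
\[
\int(u-p')_+=\sum_I\Big(\int_Iu-\tau\Big)\le T_\tau u.
\]
By approximation, for any integrable $u$ this bound holds, up to an arbitrarily small error, with a smooth $p$ taking values in $[0,\tau]$.

Let $\overline{\Omega'}\subset B_R(0)$, and write $\omega=\eta/|\eta|$ and $z=x-(x\cdot\omega)\omega$. On $B_R(0)$, the function $\psi_\infty=\kappa'(R+x\cdot\omega)/2R$ satisfies $\eta\cdot\nabla_x\psi_\infty\ge\|U\|_{L^\infty}$ for $|\eta|\ge r_1$, say. We shall have $\psi=\psi_\infty$ on $\Omega'$ for $|\eta|\ge r_1+1$. By approximation in $L^1$ we may therefore assume that $U$ is continuous.

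Given $(\eta_0,z_0)$ with $r_0\le|\eta_0|\le r_1+1$ and $|z_0|\le R$, choose $p$ for the corresponding line and $\tau=\kappa'|\eta_0|$. For the function $p(x\cdot\omega)/|\eta_0|$, the integral of $(U-\eta\cdot\nabla_x\psi)_+$ along the line is at most $T_{\kappa'|\eta|}U$ plus a small error. By continuity this is true for all $(\eta,z)$ near $(\eta_0,z_0)$.

Glue finitely many of these functions, together with $0$ on $|\eta|<2r_0$ and $\psi_\infty$ on $|\eta|>r_1$, by a partition of unity in $(\eta,z)$. The partition is annihilated by $\eta\cdot\nabla_x$ and $t\mapsto t_+$ is convex, so the bounds survive. The region $|\eta|<2r_0$ costs $O(r_0^d)$. Integrate in $(\eta,z)$, and finally cut off in $x$ between $\Omega'$ and $\partial B_R(0)$.
\end{proof}

\subsection{The Rough Part of the Potential}

Fix $y\in\R$, $\eps>0$ and $\kappa'\in(0,\kappa)$. Let $\Omega'$ be the $\eps$-neighbourhood of $\Omega$, let $U=(W-y)\chi_{\Omega'}$, and take $F,\chi_0,\psi$ from the last two lemmas. Let $\delta>0$ be small in terms of $d$ and $\kappa-\kappa'$. In an exponent, $O(\delta)$ has a constant depending only on $d$. Put
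\[
\theta=g^{-1+3\delta},\quad\beta=g^{-1-\delta},\quad\mu=g^{2-2\delta},\quad K=g^{1+2\delta},\quad\sigma=g^{-1+10\delta}
\]
and $M_1=2(M+|y|)$. To damp very high and very low frequencies we replace $H^\theta$ by
\[
A=(1-i\beta)H^\theta-iM_1g\mu(H^\theta+\mu)^{-1}.
\]
This moves each eigenvalue with $g^{2-\delta}\le|\lambda|\le Cg^2$ by $O(g^{1-\delta})$.

Let $V_<=V*\varrho_\sigma$, where $\varrho_\sigma\ge0$ is a standard mollifier of width $\sigma$, and let $V_>=V-V_<$. Let $\Pi$ be the Fourier projection onto $|\xi|\le3K$. Define
\begin{gather*}
P=-(1-i\beta)\nabla\cdot(1+i\theta F'')^{-2}\nabla,\qquad Y=gV_>\Pi,\\
B=P+gV_<+gV_>(1-\Pi)-iM_1g\mu(H_0+\mu)^{-1}.
\end{gather*}
The operator $P-H_0$ and its adjoint are $O(\theta)$ from $H^2$ to $L^2$, and for some $c_1>0$,
\begin{equation}\label{eq:ImP}
\Im\langle Pu,u\rangle\le-3c_1\beta\|\nabla u\|^2-c_1\theta\|\chi_0\nabla u\|^2.
\end{equation}
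Since $g/\mu\le\theta$, the resolvent identity gives $\|A-B-Y\|\le Cg^{3\delta}$. Both $A$ and $B$ differ from $P$ by $O(g)$. So the semigroups $e^{-itA}$ and $e^{-itB}$ are uniformly bounded for $0\le t\le1/g$.

\begin{lemma}\label{lem:rough}
The operator $e^{-iA/g}$ is similar to $e^{-iB/g}+F_1+F_2$, where
\[
\operatorname{rank}F_1\le g^{d-\delta},\qquad\|F_1\|\le g^C,\qquad\|F_2\|\le g^{-\kappa/2+O(\delta)}.
\]
\end{lemma}

\begin{proof}
Let $\nu=g^{1+\delta}$ and
\[
S=-i\int_0^\infty e^{-\nu t}e^{itH_0}Ye^{-itH_0}\,dt.
\]
Then $\|S\|\le Cg^{-\delta}$, $S=S\Pi$ and $[H_0,S]=Y-i\nu S$. In particular $S$ maps $L^2$ to $H^2$. The Fourier kernel of $S$ is that of $Y$ divided by $|\xi|^2-|\xi'|^2+i\nu$. Hence
\begin{align*}
\|S\|_2^2&\le Cg^2\int|\widehat V_>(\zeta)|^2\int_{|\xi'|\le3K}\frac{d\xi'}{(2\xi'\cdot\zeta+|\zeta|^2)^2+\nu^2}\,d\zeta\\
&\le\frac{Cg^2K^{d-1}}\nu\int\frac{|\widehat V_>(\zeta)|^2}{|\zeta|}\,d\zeta\le g^{d-\kappa+O(\delta)}.
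\end{align*}
In the last step we used $|\widehat V_>|^2\le C(\sigma|\zeta|)^\kappa|\widehat V|^2$. Next,
\[
(1+S)(B+Y)-B(1+S)=i\nu S+SY+[S,B-P]+[S,P-H_0].
\]
Here $\|Y\|+\|B-P\|\le Cg$ and $\|\Pi(P-H_0)\|\le C\theta K^2=Cg^{1+7\delta}$. Moreover,
\[
(P-H_0)S=(P-H_0)(H_0+1)^{-1}\big(S(H_0\Pi+1-i\nu)+Y\big).
\]
It follows that $(1+S)A(1+S)^{-1}=B+E_1+E_2$, where
\[
\|E_1\|_2\le g^{1+(d-\kappa)/2+O(\delta)},\qquad\|E_2\|\le Cg^{3\delta}.
\]
By Duhamel's formula, $e^{-i(B+E_1+E_2)/g}-e^{-iB/g}=E_1'+E_2'$ with $\|E_1'\|_2\le C\|E_1\|_2/g$ and $\|E_2'\|\le Cg^{-1+3\delta}$. Let $F_1$ consist of the first $\lfloor g^{d-\delta}\rfloor$ terms of the singular value decomposition of $E_1'$. The lemma follows from $s_j(E_1')\le j^{-1/2}\|E_1'\|_2$ and $\kappa<2$.
\end{proof}

\subsection{The Smooth Part of the Potential}

Lemma \ref{lem:rough} leaves room for a conjugation with condition number $g^{\kappa'/2}$.

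\begin{lemma}\label{lem:smooth}
There is an invertible operator $G$ with $\|G\|\,\|G^{-1}\|\le Cg^{\kappa'/2}$ such that, uniformly in $n\ge1$,
\[
\log\big\|\wedge^n\big(G^{-1}e^{-iB/g}G\big)\big\|\le n(y+o(1))+(g/L)^d\big(\kappa'^{-d}\X(U)+2\eps\big).
\]
\end{lemma}

\begin{proof}
Write $a\in S(m)$ if
\[
|\partial_x^\alpha\partial_\xi^\gamma a|\le C_{\alpha\gamma}\,g^{(1-10\delta)|\alpha|-(1-\delta)|\gamma|}\,m.
\]
In the variables $(g^{1-10\delta}x,g^{\delta-1}\xi)$ these are the standard classes of \cite[Chapter 4]{Zw}, with semiclassical parameter $h=g^{-9\delta}$. We denote the Weyl quantisation by $\Op$. Let $0\le\chi_1\le1$ be smooth, equal to $1$ on $B_1(0)$ and supported in $B_2(0)$. Put
\[
\psi_g=\psi(x,L\xi/g)\chi_1(\xi/K),\qquad w=g^{\psi_g/2},\qquad b=L\,\xi\cdot\nabla_x\psi_g,\qquad G=\Op(w).
\]
In the rescaled variables all derivatives of $\log w$ are $O(g^{-\delta/2})$, and $1\le w\le g^{\kappa'/2}$. So $w^{\pm1}$ are order functions, uniformly in $g$, and $w^{\pm1}\in S(w^{\pm1})$. The products of $G$ with $\Op(1/w)$, in either order, are $1+O(h)$. Therefore $\|G\|\le Cg^{\kappa'/2}$, $\|G^{-1}\|\le C$, and $G^{-1}\Op(a)=O(1)$ for $a\in S(w)$. The operators $G^{\pm1}$ preserve $H^2$.

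We now conjugate each term of $B$. The symbols $V_<$ and $\mu/(|\xi|^2+\mu)$ lie in $S(1)$, so the corresponding terms change by $O(gh)$. Let $m=K^2+|\xi|^2$. The symbol of $P-H_0$ lies in $S(\theta m)$ and $w-1\in S(wK^2/m)$, so $P-H_0$ changes by $O(h\theta K^2)=O(g^{1-2\delta})$. Since $[H_0,G]=-i\Op(bw)$ and $b\in S(LK)$,
\[
G^{-1}H_0G=H_0-i\Op(b)+O(hLK).
\]
Finally $(1-\Pi)(G-1)=O(g^{-\infty})$. So for $\|u\|=1$ the remaining term contributes at most
\[
Cg\|(1-\Pi)u\|+o(1)\le Cg\|\nabla u\|/K+o(1)\le c_1\beta\|\nabla u\|^2+Cg^{1-3\delta}
\]
to the quadratic form. Together with \eqref{eq:ImP}, this gives
\[
\Im\langle G^{-1}BGu,u\rangle\le g(y+o(1))+\langle\Op(p)u,u\rangle-c_1\beta\|\nabla u\|^2,
\]
where
\[
p=g(\Im V_<-y)-b-\frac{M_1g\mu}{|\xi|^2+\mu}-c_1(\beta+\theta\chi_0^2)|\xi|^2\in S(\theta m).
\]
Let $\Op^+$ be the anti-Wick quantisation in the rescaled variables. The symbol of $\Op(p)-\Op^+(p)$ lies in $S(h\theta m)$, so its form is at most $Ch\theta(K^2+\|\nabla u\|^2)$. As $h\theta=o(\beta)$ and $\Op^+$ preserves positivity, we conclude that
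\begin{equation}\label{eq:form}
\Im(G^{-1}BG)\le g\big(y+o(1)+Q\big),\qquad Q=g^{-1}\Op^+(p_+)\ge0.
\end{equation}

Now $\Tr Q=g^{-1}(2\pi)^{-d}\int p_+$. If $|\xi|^2\le\mu$, then $b=0$, and $p\le0$ by the choice of $M_1$. If $|\xi|\ge K$, or if $|\xi|^2\ge\mu$ and $x\notin\Omega'$, then the last term of $p$ dominates $Cg+CL|\xi|$, so again $p\le0$. Everywhere else, with $\eta=L\xi/g$,
\[
p\le g\big(W*\varrho_\sigma-y-\eta\cdot\nabla_x\psi\big).
\]
The right side is nonpositive for large $|\eta|$, and $W*\varrho_\sigma\to W$ in $L^1$. By Lemma \ref{lem:weight}, $\Tr Q\le(g/L)^d(\kappa'^{-d}\X(U)+2\eps)$. By \eqref{eq:form}, the operator induced by $G^{-1}BG/g$ on $\wedge^nL^2$ has imaginary part at most $n(y+o(1))+\Tr Q$. The bound for the semigroup follows.
\end{proof}

\begin{theorem}\label{thm:upper}
Under Assumption \ref{ass:class}, for every $y\in\R$,
\[
\limsup_{g\to\infty}\,\sup_{V\in\mathcal V}\Sigma_g(V,y)\le(1+2s)^{-d}\,\X\big((W-y)\chi_\Omega\big).
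\]
\end{theorem}

\begin{proof}
For small $\delta$ we have $\|G^{-1}F_2G\|\le g^{-\delta}$. So $e^{-iA/g}$ is similar to an operator $\mathcal M$ with $\|\mathcal M\|\le g^C$ and
\[
s_{j+r}(\mathcal M)\le s_j\big(G^{-1}e^{-iB/g}G\big)+g^{-\delta},\qquad r=\lfloor g^{d-\delta}\rfloor.
\]
Since $t+g^{-\delta}\le(1+o(1))\max(t,e^y)$, Lemma \ref{lem:smooth} yields
\[
\log\|\wedge^n\mathcal M\|\le n(y+o(1))+(g/L)^d\big(\kappa'^{-d}\X(U)+2\eps\big)+CrL.
\]
Let $\lambda_1,\dots,\lambda_n$ be eigenvalues of $H_g$ in the upper half-plane with $|\lambda_j|\ge g^{2-\delta}$. They give eigenvalues of $\mathcal M$ of modulus $\exp(\Im\lambda_j/g+o(1))$. By Weyl's inequality, for large $g$,
\[
\sum_{j\le n}\Big(\frac{\Im\lambda_j}g-y-\eps\Big)\le(g/L)^d\big(\kappa'^{-d}\X(U)+3\eps\big).
\]
The remaining eigenvalues are negligible by Lemma \ref{lem:crude}. Thus $\Sigma_g(V,y+\eps)\le\kappa'^{-d}\X(U)+4\eps$ for large $g$. Replace $y$ by $y-\eps$, and let $\eps\to0$ and $\kappa'\to\kappa$.
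\end{proof}

\section{Asymptotics for Random Potentials}

\begin{assumption}\label{ass:random}
Let $s\in[0,1/2)$ and $\kappa=1+2s$. Let $V_0,V_1\in C^\infty(\R^d)$ vanish outside $\Omega$, with $V_0$ complex-valued and $V_1>0$ in $\Omega$. Then
\[
V=V_0+V_1Z,\qquad Z(x)=\sum_{j>J}j^{-2}2^{-sj}\sum_{m\in\Z^d}\zeta_{j,m}\,\varphi(2^jx-m).
\]
Here $J\ge0$, the $\zeta_{j,m}$ are independent and uniformly distributed on the unit disc, and $\varphi\le1$ is smooth, positive on $(0,1)^d$ and zero elsewhere.
\end{assumption}

Such potentials are continuous and uniformly bounded in $L^\infty\cap H^s$, and $|Z|\le2$.

\subsection{Preliminaries}

Fix $y>0$. We allow the coefficients to range over $|\zeta_{j,m}|<3$. There are $M>y$ and a compact set $\Omega_0\subset\Omega$ such that all the resulting potentials satisfy $|V|\le M$ everywhere and $|V|\le y/8$ outside $\Omega_0$. Put $\chi=\chi_{\Omega_0}$. Let $k=\tau g/L$, with $\tau$ in a fixed compact subset of $(0,\infty)$, and
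\[
\mathcal R_k=\{\lambda:\ |\Re\lambda-k^2|<g,\ \ yg/2<\Im\lambda<3Mg\}.
\]

\begin{lemma}\label{lem:red}
There is a real orthogonal projection $\Pi=\Pi\chi$, depending on $g$ and $k$, of rank $n\le Cg^{d-1}L$, such that for all these potentials and all $\lambda\in\mathcal R_k$,
\[
\widetilde R=(H_g(V)-\lambda-iMg\Pi)^{-1}\quad\text{exists and}\quad\|\widetilde R\|\le C/g.
\]
\end{lemma}

\begin{proof}
Let $\Lambda$ be a large constant and $\Pi_0$ the Fourier projection onto $||\xi|^2-k^2|\le\Lambda g$. Let $\Pi$ be the spectral projection of $\chi\Pi_0\chi$ onto $[\Lambda^{-2},1]$. Then $n\le\Lambda^2\Tr\chi\Pi_0\chi\le Cgk^{d-2}$ and $\|(1-\Pi)\chi\Pi_0\|\le1/\Lambda$.

Suppose that $\|u\|=1$ and that $v=(H_g-\lambda-iMg\Pi)u$ has norm at most $g$. Then $\|(H_0-k^2)u\|\le Cg$ with $C$ independent of $\Lambda$. So $\|(1-\Pi_0)u\|$, and hence $\|(1-\Pi)\chi u\|$, are $O(1/\Lambda)$. Therefore
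\[
-\Im\langle v,u\rangle\ge g\big(y/2-y/8-M\|(1-\Pi)\chi u\|^2\big)\ge yg/4 .
\]
The operator is Fredholm of index zero, so the lemma follows.
\end{proof}

In a real orthonormal basis of the range of $\Pi$, the matrix
\[
\cE(\lambda,V)=1+iMg\,\Pi\widetilde R\,\Pi
\]
is complex symmetric, uniformly bounded, and holomorphic in $\lambda$ and in the coefficients of $V$. The zeros of $\det\cE(\cdot,V)$ are the eigenvalues in $\mathcal R_k$, with multiplicity. Away from them,
\begin{equation}\label{eq:wood}
\cE^{-1}=1-iMg\,\Pi(H_g-\lambda)^{-1}\Pi,\qquad(H_g-\lambda)^{-1}=\widetilde R-iMg\,\widetilde R\,\Pi\cE^{-1}\Pi\widetilde R.
\end{equation}
Define
\[
f(\lambda)=\E\log|\det\cE(\lambda,V)|-\log|\det\cE(\lambda,V_0)|.
\]
The law of $Z$ is invariant under multiplication by $e^{i\vartheta}$. Averaging over $\vartheta$ shows that $f\ge0$, and that $f=0$ for $\Im\lambda>Mg$, where there are no zeros. It also shows that $f$ does not depend on the choice of $k$, because the determinants for two choices differ by a holomorphic factor without zeros.

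By \eqref{eq:wood}, the subharmonic function $\log|\det\cE(\cdot,V_0)|\le Cn$ is at least $-Cn$ at $k^2+2iMg$. Hence $f$ has mean $O(n)$ over the rectangle $|\Re\lambda-k^2|\le g/2$, $yg\le\Im\lambda\le2Mg$.

The distribution $\Delta f/2\pi$ is the expected counting measure of the eigenvalues of $H_g(V)$ minus the counting measure for $H_g(V_0)$. Test it against
\[
\chi_2(L^2\Re\lambda/g^2)\,(\Im\lambda-yg)_+,\qquad\chi_2\in C_c^\infty(0,\infty),\quad0\le\chi_2\le1.
\]
The term containing $\chi_2''$ is $O(L^2n)$, and the other term is an integral over the line $\Im\lambda=yg$. We obtain
\begin{equation}\label{eq:green}
\E\Sigma_g(V,y)\ge\frac1\pi\int_0^\infty\chi_2(\tau^2)\,\frac{f(k^2+iyg)}{k^{d-1}L}\,\tau^d\,d\tau-o(1).
\end{equation}
It remains to bound $f$ from below.

\subsection{Small Singular Values}

\begin{lemma}\label{lem:wegner}
Let $\lambda\in\mathcal R_k$, and let $\nu(t)$ be the number of singular values of $\cE(\lambda,V)$ in $[0,t]$. Then
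\[
\E\,\nu(t)\le Ct\,g^{d-1+\kappa/2}L^3\log(g/t)\qquad(0<t\le1/2).
\]
\end{lemma}

\begin{proof}
Choose $j$ with $g\le2^j<2g$. Let $Q_a$ be the $O(g^d)$ dyadic cubes of side $2^{-j}$ that meet $\Omega_0$, and freeze all coefficients except theirs. The random part of $V$ is then $\alpha\sum_a\zeta_a\varphi_a$, where $\alpha\ge cg^{-s}L^{-2}$, $0\le\varphi_a\le C\chi_{Q_a}$ and $\int\varphi_a\ge c|Q_a|$.

The function $\Phi_t=\log\det(\cE^*\cE+t^2)$ is plurisubharmonic in the coefficients. Writing $\cE_a=\partial\cE/\partial\zeta_a$, we have
\[
\Delta_{\zeta_a}\Phi_t=4t^2\Tr\big[(\cE^*\cE+t^2)^{-1}\cE_a^*(\cE\cE^*+t^2)^{-1}\cE_a\big].
\]
Let $e_1,\dots,e_{\nu(t)}$ be orthonormal eigenvectors of $\cE^*\cE$ with eigenvalues at most $t^2$. By symmetry of $\cE$, their complex conjugates are eigenvectors of $\cE\cE^*$ with the same eigenvalues. Put $u_l=g\widetilde Re_l$. Then $\langle\cE_ae_l,\bar e_{l'}\rangle=-iM\alpha\int\varphi_au_lu_{l'}$, so
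\begin{equation}\label{eq:lap}
\Delta_{\zeta_a}\Phi_t\ge\frac{M^2\alpha^2}{t^2}h_a^2,\qquad h_a=\Big(\sum_{l,l'}\Big|\int\varphi_au_lu_{l'}\Big|^2\Big)^{1/2}\le Cn.
\end{equation}

We claim that $\sum_ah_a\ge c\,\nu(t)$. From $\cE e_l=e_l+iM\Pi u_l$ we get $\|\chi u_l\|\ge1/2M$. The equation for $u_l$ gives $\|\nabla u_l\|\le Ck$. Let $m_l$ be the mean of $u_l$ with weight $\varphi_a$. Then
\[
\int\varphi_au_lu_{l'}=m_lm_{l'}\int\varphi_a+\int\varphi_a(u_l-m_l)(u_{l'}-m_{l'}).
\]
The triangle inequality for Hilbert--Schmidt norms and Poincar\'e's inequality give
\[
h_a\ge\sum_l\int\varphi_a\big(|m_l|^2-|u_l-m_l|^2\big)\ge\sum_l\int_{Q_a}\big(c|u_l|^2-Cg^{-2}|\nabla u_l|^2\big).
\]
Summing over $a$ proves the claim, because $k/g\to0$.

By rotation invariance, $\E\Phi_t(r\zeta)$ is a convex function of $\log r$. It lies between $2n\log t$ and $Cn$ for $r\le2$. Put $q_a=1-|\zeta_a|^2$. Integration by parts on the disc gives
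\[
\frac12\sum_a\E\big[q_a\Delta_{\zeta_a}\Phi_t\big]=\frac d{dr}\E\Phi_t(r\zeta)\Big|_{r=1}\le Cn\log(1/t).
\]
By \eqref{eq:lap}, $\E\sum_aq_ah_a^2\le Ct^2\alpha^{-2}n\log(1/t)$. Each $q_a$ is uniform on $[0,1]$, so the cubes with $q_a<tg^{-d}$ contribute $O(nt)$ to $\E\sum_ah_a$. Over the other cubes, $\sum q_a^{-1}$ has expectation $O(g^d\log(g/t))$. The Cauchy--Schwarz inequality now yields
\[
\E\sum_ah_a\le Ct\alpha^{-1}(ng^d)^{1/2}\log(g/t).
\]
Insert the bounds for $\alpha$ and $n$.
\end{proof}

Fix $\kappa''>\kappa$ and put $t_0=g^{-\kappa''/2}$. By Lemma \ref{lem:wegner} and $\nu\le n$,
\[
\E(\Phi_{t_0}-\Phi_0)=\int_0^\infty\frac{2t_0^2\,\E\nu(t)}{t(t^2+t_0^2)}\,dt=o(k^{d-1}).
\]
By plurisubharmonicity, $\E\Phi_{t_0}$ is at least the value of $\Phi_{t_0}$ at $V_0$. So if $\lambda$ is not an eigenvalue of $H_g(V_0)$, then
\[
f(\lambda)\ge\sum_j\log_+\big(t_0s_j(\cE(\lambda,V_0)^{-1})\big)-o(k^{d-1}).
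\]
By \eqref{eq:wood}, $s_j(g(H_g-\lambda)^{-1})\le C+Cs_j(\cE^{-1})$, the last term being zero for $j>n$. Hence, for every $m$,
\begin{equation}\label{eq:flow}
f(\lambda)\ge\log\big\|\wedge^m\big(t_0g(H_g(V_0)-\lambda)^{-1}\big)\big\|-Cm-o(k^{d-1}).
\end{equation}

\subsection{Amplified Beams}

The right side of \eqref{eq:flow} involves only the smooth potential.

\begin{lemma}\label{lem:beams}
Fix $\tau>0$ and a small $\eps>0$, and let $U=(\Im V_0-y)\chi_\Omega$. If $g$ is large and $\lambda=k^2+iyg$ is not an eigenvalue of $H_g(V_0)$, then for some $m\le Ck^{d-1}$,
\[
\log\big\|\wedge^m\big(t_0g(H_g(V_0)-\lambda)^{-1}\big)\big\|\ge\frac{k^{d-1}L}{2\tau(2\pi)^{d-1}}\Big(\int T_{\kappa''\tau}U\,d\ell-C\eps\Big).
\]
The constant $C$ is independent of $\eps$.
\end{lemma}

\begin{proof}
By convexity of $\Omega$, we may compute $T_{\kappa''\tau}U$ with the smooth function $\Im V_0-y$ in place of $U$. So it is Lipschitz in $\ell$. It is attained by a bounded number of disjoint segments in $\overline\Omega$, with lengths bounded below.

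Cover all but measure $\eps$ of $S^{d-1}$ by finitely many disjoint closed caps of radius at most $\eps^3$. For each cap $\Theta$, take coordinates $x=(x',x_d)$ in which its centre is the last basis vector. Fill $\R^{d-1}$ with a periodic array of cubes $Q$ of side $\eps$, separated by gaps of width $3\eps^2$. For each $Q$, choose a real smooth $\chi^Q$, supported within $\eps^2$ of $Q$, with
\begin{equation}\label{eq:pou}
\sum_{l\in\Z^{d-1}}\chi^Q(x'+\eps l)^2=1.
\end{equation}
Choose also a maximising family of segments on the line through the centre of $Q$ in the direction of $x_d$.

The beams are indexed by $(\Theta,Q,I,\omega)$. Here $I=\{a\le x_d\le b\}$ belongs to this family, and $\omega\in\Theta$ satisfies $k\omega'\in(2\pi/\eps)\Z^{d-1}$. There are $(1+O(\eps))|\Theta|(k\eps/2\pi)^{d-1}$ such $\omega$. If $d=1$, the caps are the points $\pm1$ and the variable $x'$ is absent. Let $m$ be the total number of beams.

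For each beam, solve
\[
\omega\cdot\nabla\phi=\frac{V_0-iy}{2i\tau},\qquad\omega\cdot\nabla A_0=0,\qquad2ik\,\omega\cdot\nabla A_{j+1}=-e^{-L\phi}\Delta(e^{L\phi}A_j),
\]
with $\phi=0$, $A_0=\chi^Q$ and $A_{j+1}=0$ on $x_d=b$. On bounded sets, $A_j$ and its derivatives are $O((L^2/k)^j)$. Each $A_j$ is supported on the lines of direction $\omega$ through the support of $\chi^Q$ in that plane. Put
\begin{align*}
u&=e^{ik\omega\cdot(x',x_d-b)}\,e^{L\phi}(A_0+\dots+A_{j_0})\,\rho_1(x_d),\\
v&=e^{ik\omega\cdot(x',x_d-b)}\,\eps^{1-d}\chi^Q(x')\,L^2\rho_2\big(L^2(x_d-b)\big),
\end{align*}
where $\rho_1\in C_c^\infty(a,R+1)$ equals $1$ on $[a+\eps,R]$, and $\rho_2\in C_c^\infty(0,1)$ has integral $1$.

Let $\Gamma=\frac1{2\tau}\int_IU$. On the beam, $\Re\phi\le-\Gamma+C\eps$ for $a\le x_d\le a+\eps$. Since $y>0$, the same holds for $x_d\ge R$ if $R$ is large. The transport equations leave a remainder $O(g^C(L^2/k)^{j_0})$. So we can fix $R$ and $j_0$, independently of $\eps$, such that for large $g$,
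\begin{equation}\label{eq:beam}
\|(H_g(V_0)-\lambda)u\|\,\|v\|\le g^{1-\Gamma+C\eps}.
\end{equation}

Consider the $m\times m$ matrix $(\langle u,\tilde v\rangle)$, divided into blocks indexed by $(\Theta,Q,I)$. The number of blocks is independent of $g$, and all entries are $O(g^C)$. Entries for different caps are $O(g^{-\infty})$ by non-stationary phase. For a common cap, the supports of $u$ and $\tilde v$ are disjoint if the cubes differ. They are also disjoint if the cubes agree and the segment of $\tilde v$ precedes that of $u$.

In a diagonal block, the amplitude of $u$ on the support of $\tilde v$ is $\chi^Q+O(1/L)$, together with all $x'$-derivatives. By \eqref{eq:pou}, the entries are
\[
\delta_{\omega\tilde\omega}+O\big(L^{-1}(1+k|\omega'-\tilde\omega'|)^{-d}\big),
\]
so the block is $1+O(1/L)$ in norm. Up to $O(g^{-\infty})$, the matrix is thus block triangular with an inverse of polynomially bounded norm. Hence its determinant has modulus at least $2^{-m}$.

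Write $u=(H_g(V_0)-\lambda)^{-1}(H_g(V_0)-\lambda)u$ in this determinant. Hadamard's inequality and \eqref{eq:beam} give
\[
\big\|\wedge^m\big(t_0g(H_g(V_0)-\lambda)^{-1}\big)\big\|\ge2^{-m}\prod_{\text{beams}}g^{\Gamma-\kappa''/2-C\eps}.
\]
The sum of $\Gamma-\kappa''/2$ over one family of segments is $T_{\kappa''\tau}U/2\tau$. The sum over $\Theta$, $Q$ and $\omega$ is then a Riemann sum for the stated integral.
\end{proof}

\subsection{The Weyl Law}

Whenever the derivative exists, put
\[
\mathcal N(W)=\frac d{dy}\X(W+y\chi_\Omega)\Big|_{y=0}.
\]

\begin{theorem}\label{thm:weyl}
Under Assumption \ref{ass:random}, the following limits hold in $L^1(\mathbb P)$ as $g\to\infty$.
\begin{enumerate}[label=\rm(\alph*)]
\item For every $y\ge0$, $\ \Sigma_g(V,y)\to\kappa^{-d}\X((\Im V-y)\chi_\Omega)$.
\item $(L/g)^dN_+(H_g)\to\kappa^{-d}\mathcal N(\Im V)$, and
\[
(L/g)^dN(H_g)\to\kappa^{-d}\big(\mathcal N(\Im V)+\mathcal N(-\Im V)\big).
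\]
\end{enumerate}
Almost surely, for almost every $(\ell,\tau)$ a unique family $\mathcal I_\tau(\ell)$ in $\overline\Omega$ attains $T_\tau(\Im V)(\ell)$, and
\begin{equation}\label{eq:N}
\mathcal N(\Im V)=\frac1{(2\pi)^d}\int\!\!\int_0^\infty|\mathcal I_\tau(\ell)|\,\tau^{d-1}d\tau\,d\ell.
\end{equation}
\end{theorem}

\begin{proof}
(a) Denote the claimed limit by $\Sigma(y)$, and use the same formula to define $\Sigma(y)$ for $y<0$. Let $y>0$. Combine \eqref{eq:green}, \eqref{eq:flow} and Lemma \ref{lem:beams} by Fatou's lemma, which applies because $f\ge0$. Letting $\chi_2\uparrow1$ and $\kappa''\downarrow\kappa$, we find
\[
\liminf_{g\to\infty}\E\Sigma_g(V,y)\ge\frac1{(2\pi)^d}\int\!\!\int_0^\infty T_{\kappa\tau}U\,\tau^{d-1}d\tau\,d\ell=\kappa^{-d}\X\big((\Im V_0-y)\chi_\Omega\big).
\]
Apply this conditionally on the coefficients with $j\le J'$, which we absorb into $V_0$. By Fatou's lemma again, and letting $J'\to\infty$, we get $\liminf\E\Sigma_g(V,y)\ge\E\Sigma(y)$. By monotonicity of $\Sigma_g$ and continuity of $\Sigma$, this extends to $y=0$.

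Theorem \ref{thm:upper} with $W=M\chi_\Omega$ shows that $\Sigma_g(V,y)$ is uniformly bounded. With $W=\Im V$ it shows that $\limsup\Sigma_g(V,y)\le\Sigma(y)$ for every realisation. Hence
\begin{equation}\label{eq:plus}
\E\big(\Sigma_g(V,y)-\Sigma(y)\big)_+\to0\qquad(y\in\R),
\end{equation}
and (a) follows.

(b) Fix $\tau>0$ and a line that meets $\Omega$ and lies in no dyadic hyperplane. The number of segments in a maximising family is bounded, so such families exist by compactness. The quantity $T_\tau(\Im V)$ is convex in each $\Im\zeta_{j,m}$, and so is almost surely differentiable in each. It follows that almost surely all maximising families give the same integral to each function $V_1\varphi(2^jx-m)$. These integrals determine a finite union of segments in $\ell\cap\overline\Omega$, so the maximiser is unique.

By compactness, maximisers for $\Im V+y\chi_\Omega$ converge to it as $y\to0$. Hence $T_\tau(\Im V+y\chi_\Omega)$ has derivative $|\mathcal I_\tau(\ell)|$ at $y=0$. Fubini's theorem and dominated convergence give \eqref{eq:N}.

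For $y>0$ we have
\begin{equation}\label{eq:sand}
\frac{\Sigma_g(V,0)-\Sigma_g(V,y)}y\le\Big(\frac Lg\Big)^dN_+(H_g)=\frac{\Sigma_g(V,-y)-\Sigma_g(V,0)}y.
\end{equation}
Let $g\to\infty$, using (a) and \eqref{eq:plus}, and then let $y\to0$. This gives the limit for $N_+$. The lower half-plane is treated by passing to $\overline V$, which also satisfies Assumption \ref{ass:random}. Negative eigenvalues lie in $[-Mg,0)$ and are negligible by Lemma \ref{lem:crude}.
\end{proof}

\section{Sharp Constants}

\begin{theorem}\label{thm:sharp}
\begin{enumerate}[label=\rm(\alph*),wide,labelindent=0pt]
\item For every bounded, compactly supported $V$,
\begin{align*}
\limsup_{g\to\infty}\frac{(\log g)^d}{g^{d+1}}\sum_\lambda|\Im\lambda|
&\le\frac1{d(d+1)(2\pi)^d}\int\Big(\int_\ell|\Im V|\Big)^{d+1}d\ell\\
&\le\frac{2^{1-d}|S^{d-1}|}{d(d+1)|S^d|}\Big(\int|\Im V|^{(d+1)/2}dx\Big)^2.
\end{align*}
Neither constant can be lowered in the bound for the left side.
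\item For every $p\ge1$, as $g\to\infty$,
\[
\sup_{|V|\le\chi_\Omega}\sum_\lambda(\Im\lambda)_+^p\sim\frac{(d+1)!\,\Gamma(p+1)}{\Gamma(p+d+1)}\,\frac{|\Omega|^2g^{d+p}}{(2\pi\log g)^d}.
\]
\item As $g\to\infty$,
\[
1-o(1)\le\frac{(2\pi\log g)^d}{(d+1)|\Omega|^2g^d}\sup_{|V|\le\chi_\Omega}N_+(H_g)\le\Big(1+\frac1d\Big)^d+o(1).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
We take $s=0$. The lower bounds come from the potentials
\begin{equation}\label{eq:ex}
V=\frac{W(i+\eps Z)}{1+2\eps}\qquad(0<\eps<1/2),
\end{equation}
where $W$ is smooth, positive in $\Omega$ and zero elsewhere. They satisfy Assumption \ref{ass:random}, $|V|\le W$ and $\Im V\ge0$. Moreover $\Im V\to W$ uniformly as $\eps\to0$.

(a) Apply Theorem \ref{thm:upper} to $V$ and $\overline V$, with $W=(\Im V)_\pm$, and use \eqref{eq:Xpos}. This gives the first inequality. By Theorem \ref{thm:weyl}(a), it is almost surely an equality for \eqref{eq:ex}.

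The second inequality is trivial for $d=1$. For $d\ge2$, Drouot \cite{Dr} proved that the norm of the X-ray transform from $L^{(d+1)/2}(\R^d)$ to $L^{d+1}(d\ell)$ is attained at $W=(1+|x|^2)^{-1}$. For this function,
\[
\int\Big(\int_\ell W\Big)^{d+1}d\ell=\frac{\pi^d}2|S^{d-1}||S^d|,\qquad\int W^{(d+1)/2}dx=\frac{|S^d|}2,
\]
which gives the stated constant. Smooth truncations of $W$ in \eqref{eq:ex} show that it is sharp.

(b) Computing $\int_\Omega\int_\Omega dx\,dx'$ in polar coordinates about $x$ gives the classical identity $\int|\ell\cap\Omega|^{d+1}d\ell=d(d+1)|\Omega|^2$. So $\X(\chi_\Omega)=(2\pi)^{-d}|\Omega|^2$, and Theorem \ref{thm:upper} gives
\begin{equation}\label{eq:sup}
\sup_{|V|\le\chi_\Omega}\Sigma_g(V,y)\le(2\pi)^{-d}|\Omega|^2(1-y)_+^{d+1}+o(1)\qquad(y\in\R).
\end{equation}
By Theorem \ref{thm:weyl}(a), the potentials \eqref{eq:ex} with $W\uparrow\chi_\Omega$ and $\eps\to0$ approach this bound in expectation, for all $y\ge0$. This proves the case $p=1$. For $p>1$, integrate against $p(p-1)y^{p-2}dy$ over $(0,1)$.

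(c) By \eqref{eq:sand}, $(L/g)^dN_+\le d\,\Sigma_g(V,-1/d)$, and \eqref{eq:sup} gives the upper bound. For the lower bound, choose for each $g$ a potential that nearly maximises $\Sigma_g(V,0)$. By (b), \eqref{eq:sand} and \eqref{eq:sup}, it satisfies
\[
(L/g)^dN_+\ge(2\pi)^{-d}|\Omega|^2\,\frac{1-(1-y)^{d+1}}y-o(1)\qquad(0<y<1).
\]
Let $y\to0$.
\end{proof}

\end{document}
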